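# Square-root cancellation fails in the prime geodesic theorem for congruence hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main term in the prime geodesic theorem for a hyperbolic 3-manifold is $X^2/2$. We prove that for every congruence arithmetic manifold, compact or not, the remainder is $\Omega_\pm(X^{5/4})$ and has average size at least $X^{5/4}$. So the square-root bound $O(X^{1+\varepsilon})$ is false. The cause is an oscillation like that in the Gauss circle problem, and we compute its Fourier coefficients. For the Picard group we also lower the mean square exponent from $3/2$ to $41/30$ and prove the pointwise exponent $29/19$.

## 1. Introduction

For a cofinite Kleinian group $\Gamma$, put
$$\psi(X)=\sum_{N(P)\le X}\log N(P_0),\qquad E(X)=\psi(X)-\sum_{1<s_j\le 2}\frac{X^{s_j}}{s_j}.$$
Here $P$ runs over the loxodromic (including hyperbolic) conjugacy classes, $P_0$ is an associated primitive element, and $s_j(2-s_j)$ are the Laplace eigenvalues. We write $s_j=1+it_j$.

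The basic question is the true size of $E(X)$. The analogy with primes and with surfaces suggests $E(X)\ll X^{1+\varepsilon}$. This possibility is raised, with doubts, in [BCCFL, Remarks 1.5 and 3.1]. The question is left open in [CCL], and [Ka2] calls $1+\varepsilon$ the seemingly optimal exponent.

### Previous results

*Lower bounds.* The best I know is Nakasuji's [Na], which corresponds to $\Omega_\pm(X(\log\log X)^{1/3})$.

*Mean square.* For the Picard group $\mathrm{PSL}_2(\mathbb Z[i])$, Chatzakos, Cherubini and Laaksonen [CCL] and Kaneko [Ka1] proved $E(X)\ll X^{3/2+\varepsilon}$ in mean square.

*Pointwise bounds.* Sarnak [Sa] proved the exponent $5/3$ in general. For the Picard group this was lowered in a series of papers, including [BCCFL] ($13/8$), [BBCL] ($67/42$) and [Qi] ($242/153$). The most recent is by Li and Qi [LQ], with $36/23=1.565\ldots$.

An earlier preprint of Kaneko [Ka2] announces the pointwise exponent $255/172$, and a second moment bound which gives the exponent $35/24$. These claims are not adopted in [LQ], and I do not use them. If correct, they would supersede (1.2) below, but none of our other results.

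### New results

Let $F\subset\mathbb C$ be a number field with exactly one complex place, given by this inclusion. Let $B/F$ be a quaternion algebra ramified at all real places, and $\mathcal M$ a maximal order. Let $\tilde\Gamma$ be a subgroup of the norm one group $\mathcal M^1$ containing $-1$ and a principal congruence subgroup. We call $\Gamma=\tilde\Gamma/\{\pm1\}$ a *congruence group*. All Bianchi groups are examples, and every commensurability class of arithmetic Kleinian groups contains one.

**Theorem 1.** *For every congruence group, as $V\to\infty$,*
$$\frac1V\int_V^{2V}|E(X)|\,dX\gg V^{5/4}.$$
*Moreover, for each choice of sign, $V^{-5/4}\sup_{V\le X\le 2V}(\pm E(X))\to+\infty$.*

This follows from an exact formula. Write $e(x)=e^{2\pi ix}$.

**Theorem 2.** *For every congruence group, every $\rho>0$ and every $w\in C_c^\infty(0,\infty)$,*
$$\lim_{R\to\infty}\frac1R\int w\Big(\frac rR\Big)\frac{E(r^2)}{r^{5/2}}\,e(\rho r)\,dr=\frac{e(3/8)\,c(\rho)}{2\pi\rho^{3/2}}\int w,$$
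*where $c(\rho)$ is the absolutely convergent series (4.1). For the Picard group,*
$$c(\rho)=\frac1\pi\sum_{\substack{k/m\in\mathbb Q(i)\\ |k/m|=\rho}}\frac{1}{|m|^4}\prod_{\mathfrak p\mid m}(1-N\mathfrak p^{-2})^{-1}\sum_{y\in(\mathbb Z[i]/m)^\times}e\Big(\Re\frac{k(y+y^{-1})}{m}\Big),$$
*with fractions written in lowest terms.*

Thus $X^{-5/4}E(X)$ has the formal Fourier series $\pi^{-1}\sum_\rho c(\rho)\rho^{-3/2}\cos(2\pi\rho\sqrt X-3\pi/4)$, an analogue of Hardy's series for the circle problem.

**Theorem 3.** *For the Picard group,*
$$\Big(\frac1V\int_V^{2V}|E(X)|^2dX\Big)^{1/2}\ll V^{41/30+\varepsilon},\tag{1.1}$$
$$E(X)\ll X^{29/19+\varepsilon}.\tag{1.2}$$

So the mean square exponent lies in $[1.25,\,1.3667]$. I conjecture that it is $5/4$, but do not prove this.

Theorem 3 uses the mean Lindelöf theorem from the preprint [LQ]. With the weaker moment bound of [Qi], the same proof gives $31/22<3/2$ and $127/82<36/23$. Theorems 1 and 2 use neither paper.

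### Method

The function $\psi(X)$ counts traces $n$ in a disc of radius about $\sqrt X$, weighted by quadratic $L$-values at $1$. This point of view is due to Kuznetsov and Bykovskii [By]; see also [SY, CWZ]. A link with the circle problem was used for upper bounds in [BBCL].

We apply Poisson summation to these $L$-values, twisted by $e(\rho|n|)$. Weil's bound then leaves an error slightly larger than the main term. The vertical Sato–Tate law saves a power of the logarithm, which is just enough. The new ingredients in Theorem 3 are a sixth moment bound for the tails of the $L$-values and a separate treatment of each smoothing scale.

Implied constants may depend on $\Gamma$, $\varepsilon$, $\rho$ and fixed test functions.

## 2. Traces and $L$-values

Let $\mathcal O$ and $\mathfrak d$ be the ring of integers and the different of $F$. The letter $v$ runs over the $r_1\ge0$ real places. For a prime $\mathfrak p$ we write $p=N\mathfrak p$. For $x=(x_0,(x_v))\in F_\infty=\mathbb C\times\mathbb R^{r_1}$, put
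$$\operatorname{Tr}x=2\Re x_0+\sum_v x_v,\qquad \|x\|=2|x_0|,\qquad \sigma(x)=\prod_v(4-x_v^2)_+^{1/2}.$$
Set $\hat G(\xi)=\int_{F_\infty} G(x)e(\operatorname{Tr}x\xi)\,dx$, and let $\mathcal V$ be the covolume of $\mathcal O$. The transform $\hat\sigma$ is taken in the real variables only. If $r_1=0$, then $\sigma=\hat\sigma=1$.

Call $n\in\mathcal O$ *admissible* if $|n|>2$ and all $|n_v|<2$. All but finitely many loxodromic classes $P$ have an admissible trace $n$, and then $\sqrt{N(P)}=|n|+O(1/|n|)$.

A root of $y^2-ny+1$ generates a totally complex quadratic extension $K_n/F$. Let $\chi_n$ be its character and $\mathfrak D$ its relative discriminant, and write $(n^2-4)=\mathfrak D\mathfrak f^2$. The units of relative norm one in $K_n$ form a group of rank one with bounded torsion. By Northcott's theorem, the modulus of a generator modulo torsion is bounded away from $1$. Hence:

$$\text{each field equals } K_n \text{ for } O(\log R) \text{ admissible } n \text{ with } |n|\le R.\tag{2.1}$$

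Let $\nu_{\mathfrak q}(n)$ be the number of roots of $y^2-ny+1$ modulo $\mathfrak q$. Following Zagier, define
$$\mathcal L(s,n)=\frac{\zeta_F(2s)}{\zeta_F(s)}\sum_{\mathfrak q}\frac{\nu_{\mathfrak q}(n)}{N\mathfrak q^s}=\sum_{\mathfrak q}\frac{\lambda_{\mathfrak q}(n)}{N\mathfrak q^s},\qquad \ell(n)=\mathcal L(1,n).$$

**Lemma 1.** *For admissible $n$ we have $\mathcal L(s,n)=P_n(s)L(s,\chi_n)$, where*
$$P_n(s)=\sum_{\mathfrak a}\frac{\beta_n(\mathfrak a)}{N\mathfrak a^s}=\prod_{\mathfrak p^f\|\mathfrak f}\Big(\sum_{j=0}^fp^{j(1-2s)}-\chi_n(\mathfrak p)p^{-s}\sum_{j=0}^{f-1}p^{j(1-2s)}\Big).$$

*Proof.* Work over $\mathcal O_{\mathfrak p}$, with uniformizer $\varpi$. After a translation, the polynomial is $\varpi^{2f}g(y/\varpi^f)$, where $g$ defines the maximal order. If $g$ has $\nu_j^0$ roots modulo $\mathfrak p^j$, then $\sum\nu^0_jz^j=(1+z)/(1-\chi_n(\mathfrak p)z)$. Also $\nu_{\mathfrak p^j}=p^{\lfloor j/2\rfloor}$ for $j<2f$, and $\nu_{\mathfrak p^j}=p^f\nu^0_{j-2f}$ for $j\ge2f$. Sum over $j$ with $z=p^{-s}$ and divide by $1+z$. ∎

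We record three consequences. First,
$$\sum_{\mathfrak a}|\beta_n(\mathfrak a)|N\mathfrak a^{-1/2}\ll|n|^\varepsilon,\qquad \ell(n)\ll|n|^\varepsilon.\tag{2.2}$$
Second, with $\gamma(s)=N\mathfrak d^{s/2}\Gamma_{\mathbb C}(s)\Gamma_{\mathbb R}(s+1)^{r_1}$, the function
$$(|n^2-4|\sigma(n))^s\gamma(s)\mathcal L(s,n)\tag{2.3}$$
is entire and invariant under $s\mapsto1-s$. Third,
$$N\mathfrak f\cdot P_n(1)=\prod_{\mathfrak p}I_{\mathfrak p},\qquad I_{\mathfrak p}=\sum_{j=0}^f i_j,\qquad i_0=1,\quad i_j=p^j\Big(1-\frac{\chi_n(\mathfrak p)}p\Big)\ \ (j\ge1).\tag{2.4}$$

For $\xi\in F$, define its denominator and its Kloosterman sum by
$$\mathfrak m=\mathfrak m(\xi)=\{x\in\mathcal O:x\xi\in\mathfrak d^{-1}\},\qquad \operatorname{Kl}(\xi)=\sum_{y\in(\mathcal O/\mathfrak m)^\times}e\big(\operatorname{Tr}\xi(y+y^{-1})\big).$$
For coprime denominators, $\operatorname{Kl}(\xi_1+\xi_2)=\operatorname{Kl}(\xi_1)\operatorname{Kl}(\xi_2)$. Weil's bound (see [BM]) is $\operatorname{Kl}(\xi)\ll\tau(\mathfrak m)N\mathfrak m^{1/2}$, where $\tau$ is the divisor function.

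Let $a_{\mathfrak q}(\xi)$ be the mean of the periodic function $\lambda_{\mathfrak q}(n)e(-\operatorname{Tr}n\xi)$ over $n\in\mathcal O$. The next lemma is the analogue of a computation of Peter [Pe] over $\mathbb Q$.

**Lemma 2.** *We have $a_{\mathfrak q}(\xi)=0$ unless $\mathfrak m\mid\mathfrak q$. For fixed $s>1/2$,*
$$\sum_{\mathfrak q}|a_{\mathfrak q}(\xi)|N\mathfrak q^{-s}\ll|\operatorname{Kl}(\xi)|N\mathfrak m^{-1-s}.$$
*Furthermore,*
$$a(\xi):=\sum_{\mathfrak q}\frac{a_{\mathfrak q}(\xi)}{N\mathfrak q}=\frac{\operatorname{Kl}(\xi)}{N\mathfrak m^2}\prod_{\mathfrak p\mid\mathfrak m}(1-p^{-2})^{-1}.$$

*Proof.* The number $\nu_{\mathfrak q}(n)$ counts units $y$ modulo $\mathfrak q$ with $y+y^{-1}\equiv n$. So its Fourier coefficient at $\xi$ is $\operatorname{Kl}(\xi)\varphi(\mathfrak q)/(\varphi(\mathfrak m)N\mathfrak q)$ if $\mathfrak m\mid\mathfrak q$, and zero otherwise. Multiplying Euler factors gives
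$$\sum_{\mathfrak q}\frac{a_{\mathfrak q}(\xi)}{N\mathfrak q^s}=\frac{\operatorname{Kl}(\xi)}{N\mathfrak m^{1+s}}\,\zeta_F(2s)\prod_{\mathfrak p\nmid\mathfrak m}(1-p^{-1-s})$$
as an identity of series indexed by ideals. All the claims follow. ∎

Let $\mu(n)=\frac12\sum\log N(P_0)$, summed over the $\tilde\Gamma$-classes of trace $n$. Each loxodromic class of $\Gamma$ has two lifts, so $\mu(n)$ is the contribution of $n$ to $\psi$. We need the following form of the Kuznetsov–Bykovskii formula (compare [CWZ]).

**Lemma 3.** *There are a finite set $S$ of primes and a continuous function $\omega\ge0$ on $\mathcal O_S=\prod_{\mathfrak p\in S}\mathcal O_{\mathfrak p}$, not identically zero, with the following properties.*

*(a) For all but $O(\log R)$ admissible $n$ with $|n|\le R$, the elements of trace $n$ have cyclic centralizer in $\Gamma$, and*
$$\mu(n)=|n^2-4|\,\sigma(n)\,\omega(n)\,\ell(n).$$
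*For every admissible $n$ we have $\mu(n)\ll|n|^{2+\varepsilon}$.*

*(b) We have $\omega(n)=\sum_\eta\hat\omega(\eta)e(\operatorname{Tr}n\eta)$ with $\hat\omega(\eta)\ll N\mathfrak m(\eta)^{-3/2}$. Here $\eta$ runs over the classes in $F/\mathfrak d^{-1}$ with denominator supported on $S$. In particular $\sum|\hat\omega(\eta)|<\infty$.*

*(c) If $\tilde\Gamma=\mathrm{SL}_2(\mathcal O)$, then $\omega$ is constant.*

*Proof.* Let $S$ contain the primes that divide the level, ramify in $B$, or ramify in a quadratic extension of $F$ generated by a root of unity. Write $\tilde\Gamma=B^1\cap\mathcal K$, where $\mathcal K=\mathcal K_S\times\prod_{\mathfrak p\notin S}\mathcal M^1_{\mathfrak p}$. Call $n$ *exceptional* if $\chi_n$ is unramified at all primes outside $S$. This allows only finitely many fields, so (2.1) bounds the number of exceptional $n$.

*Global step.* This is the standard stabilization argument [LL]. Below, $c$ denotes positive constants independent of $n$.

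Let $\theta=\theta_\infty\otimes1_{\mathcal K}$, where $\theta_\infty\ge0$ is a test function on $\mathrm{SL}_2(\mathbb C)\times\mathrm{SU}(2)^{r_1}$ with orbital integral $J>0$ on the unique class of trace $n$. For $x\in B_{\mathbb A}^\times$, put
$$k(x)=\sum_{g\in B^1,\ \operatorname{tr}g=n}\theta(x^{-1}gx).$$
By strong approximation and unfolding, $\int_{B^1\backslash B^1_{\mathbb A}}k=cJ\sum\log N(P_0)/m(g)$. The sum is over $\tilde\Gamma$-classes of trace $n$, and $m(g)$ is the order of the torsion subgroup of the centralizer. This order is bounded, and equals $2$ unless $n$ is exceptional.

By Fourier inversion on $\mathbb A^\times/F^\times\mathbb A^{\times2}$, the same integral equals
$$c\sum_{\kappa^2=1}\int_{\mathbb A^\times B^\times\backslash B_{\mathbb A}^\times}k(x)\kappa(\operatorname{nrd}x)\,dx.$$
Only idele class characters $\kappa$ unramified at the primes outside $S$ contribute.

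The elements of $B^1$ of trace $n$, if there are any, form one $B^\times$-class with centralizer $K_n^\times$. Unfolding shows that only $\kappa=1$ and $\kappa=\chi_n$ survive. The second term is bounded by the first, and is absent unless $n$ is exceptional. By the class number formula, the first term is
$$cJ\,N\mathfrak D^{1/2}L(1,\chi_n)\,O_S(n)\prod_{\mathfrak p\notin S}O_{\mathfrak p}(n).$$
Here $O_S$ and $O_{\mathfrak p}$ are the orbital integrals of the factors of $1_{\mathcal K}$ over the local quotients $K_{n,\mathfrak p}^\times\backslash B_{\mathfrak p}^\times$, with maximal compact subgroups of mass one. If $K_n$ does not embed in $B$, one of these integrals is empty and the formula still holds.

*Local step.* The function $1_{\mathcal K_S}$ is a finite sum of products of locally constant functions $\theta_{\mathfrak p}$ on $\mathcal M_{\mathfrak p}^1$. The exponent $f$, the splitting symbol $\chi$, and $i_j$, $I_{\mathfrak p}$ make sense for any trace $t\in\mathcal O_{\mathfrak p}\setminus\{\pm2\}$.

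If $B_{\mathfrak p}$ is split, classifying lattices by their multiplier rings shows that the orbital integral of $\theta_{\mathfrak p}$ is
$$\sum_{l=0}^f i_{f-l}\,\bar\theta_{\mathfrak p}(g_l).$$
Here $\bar\theta_{\mathfrak p}$ is the average under $\mathrm{GL}_2(\mathcal O_{\mathfrak p})$-conjugation, and $g_l$ represents the unique class of trace $t$ that is scalar modulo $\mathfrak p^l$ but not modulo $\mathfrak p^{l+1}$. In particular $O_{\mathfrak p}=I_{\mathfrak p}$ for $\mathfrak p\notin S$. By (2.4), this proves (a) and (c) with
$$\omega=c\,O_S\Big/\prod_{\mathfrak p\in S}I_{\mathfrak p}.$$
This function is positive at the trace of any regular element of $\mathcal K_S$.

For (b), let $\omega_{\mathfrak p}$ be the orbital integral of $\theta_{\mathfrak p}$ divided by $I_{\mathfrak p}$. It is locally constant away from $\pm2$. We claim that near $\pm2$ it depends only on $(f,\chi)$, and equals a constant plus $O(p^{-f})$. By symmetry it suffices to treat $t$ near $2$.

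Suppose $B_{\mathfrak p}$ is split and $\theta_{\mathfrak p}$ is defined modulo $\mathfrak p^h$. For $l\ge h$ we have $g_l\equiv1\pmod{\mathfrak p^h}$. For $l<h$ we may take
$$g_l=\begin{pmatrix}1&\varpi^l\\(t-2)\varpi^{-l}&t-1\end{pmatrix}\equiv\begin{pmatrix}1&\varpi^l\\0&1\end{pmatrix}\pmod{\mathfrak p^h}.$$
Since $i_{f-l}/I_{\mathfrak p}=p^{-l}(1-1/p)+O(p^{-f})$, the claim follows.

If $B_{\mathfrak p}$ is a division algebra, the class of trace $t$ shrinks to $1$ as $t\to2$. Then $\omega_{\mathfrak p}=(1-\chi)\theta_{\mathfrak p}(1)/I_{\mathfrak p}$, and the claim holds again.

So on the shell $\operatorname{ord}_{\mathfrak p}(t\mp2)=j$, the function $\omega_{\mathfrak p}$ is a constant plus $O(p^{-j/2})$. It is invariant under translation by $\mathfrak p^{j+O(1)}$, and the shell has measure at most $p^{-j}$. Its Fourier coefficients of conductor $\mathfrak p^l$ are therefore $\ll\sum_{j\ge l-O(1)}p^{-3j/2}\ll p^{-3l/2}$. ∎

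Fix a smooth $\phi\ge0$ of integral one, supported in $[-\frac1{10},\frac1{10}]$. Put
$$\Phi(s)=\int\phi(t)e^{2st}dt,\qquad E_T(X)=\int\phi(t)E(Xe^{2t/T})\,dt.$$

**Lemma 4.** *Suppose that $T=1$, or that $\Gamma$ is the Picard group and $1\le T\le X$. Then*
$$E_T(X)=2\Re\sum_{t_j>0}\frac{X^{s_j}}{s_j}\Phi(s_j/T)+O(X^{1+\varepsilon}).$$
*In particular $E_1(X)\ll X^{1+\varepsilon}$.*

*Proof.* Let $G_0$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$G(x)=G_0(x)\int\phi(t)1_{x\le\log X+2t/T}\,dt.$$
Apply the Selberg trace formula ([EGM, §6.5], [Fr]) to $g(x)=e^{|x|}G(|x|)$. Its transform is $h(t)=\tilde G(1+it)+\tilde G(1-it)$, where
$$\tilde G(s)=\int G(x)e^{sx}dx=\frac1s\Big(X^s\Phi(s/T)-\int G_0'(x)e^{sx}dx\Big).$$

The loxodromic denominators are $N(P)+O(1)$, times a torsion factor which is $1$ for non-exceptional traces. So the loxodromic term is the smoothed $\psi$, up to $O(X^{1+\varepsilon})$. The discrete spectrum gives the smoothed main terms and the stated sum, up to $O(X)$.

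Terms involving $g(0)$ or $g''(0)$ vanish. The remaining terms are either $O(\int|g|)=O(X)$, or integrals of $h$ against the logarithmic derivative of the gamma function or of the scattering determinant. We have $h(t)\ll X(1+|t|)^{-1}(1+|t|/T)^{-A}$, so these integrals are $O(X)$ when $T=1$. For the Picard group the scattering determinant is $\pi\zeta_F(s-1)/((s-1)\zeta_F(s))$, and they are $O(X^{1+\varepsilon})$. ∎

## 3. Kloosterman sums near a circle

Fix $\rho>0$, and for $R\ge1$ put
$$W_R(\xi)=\big(1+R\,\big|\|\xi\|-\rho\big|\big)^{-4}\prod_v(1+|\xi_v|)^{-5/4}.$$

**Lemma 5.** *Uniformly for integral ideals $\mathfrak s$ and $\eta\in F_\infty$,*
$$\sum_{\xi\in(\mathfrak{sd})^{-1}}W_R(\xi+\eta)\ll N\mathfrak s/R+N\mathfrak s^{1/3}.$$

*Proof.* Put $Z=N\mathfrak s$. Nonzero elements of an ideal have norm at least that of the ideal. Subdividing boxes, we obtain two facts:

- Each unit box contains $O(Z)$ points of $(\mathfrak{sd})^{-1}$.
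- The region $|x_0|\le Y$, $|x_v|\le Y_v$ contains $O(Y^2\prod Y_v/Z)$ nonzero points of $\mathfrak s$.

By the first fact, the terms with $|\|\xi+\eta\|-\rho|>\rho/2$ contribute $O(ZR^{-4})$.

Now let $\rho/2\le\rho'\le2\rho$ and $0<\delta\le\rho/8$. The product of the annulus $|\|\xi\|-\rho'|\le\delta$ with any unit cube in $\mathbb R^{r_1}$ has a smooth majorant of mass $O(\delta)$ whose Fourier transform is
$$\ll\delta|x_0|^{-1/2}(1+\delta|x_0|)^{-2}\prod_v(1+|x_v|)^{-2}.$$
Apply Poisson summation and use the second fact dyadically. This shows that the set contains $O(Z\delta+\delta^{-1/2})$ points of any translate of $(\mathfrak{sd})^{-1}$. Enlarging $\delta$ to $\rho Z^{-2/3}/8$ if necessary gives $O(Z\delta+Z^{1/3})$. Take $\delta=\rho/(8R)$ and sum over annuli and cubes. ∎

We use the vertical Sato–Tate law [Kz] for the rational Kloosterman sums $S(b,b;p)=S(b^2,1;p)$, as in [FM]. It gives
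$$p^{-3/2}\sum_{b\in\mathbb F_p^\times}|S(b,b;p)|\longrightarrow\frac8{3\pi}<0.85\qquad(p\to\infty).\tag{3.1}$$
The next lemma is the key estimate. The factorization of the modulus follows Hooley [Ho] and Fouvry–Michel [FM].

**Lemma 6.** *Uniformly for $Z_0\ge1$, $R\ge3$ and $\eta\in F_\infty$,*
$$\sum_{\substack{\xi\in F\\ N\mathfrak m(\xi)>Z_0}}\frac{|\operatorname{Kl}(\xi)|}{N\mathfrak m^2}\cdot\frac{W_R(\xi+\eta)}{1+N\mathfrak m/R^2}\ll Z_0^{-1/7}+(\log R)^{-1/10}.$$

*Proof.* Let $\Sigma(Z)$ be the sum of $|\operatorname{Kl}(\xi)|N\mathfrak m^{-2}W_R(\xi+\eta)$ over $Z<N\mathfrak m\le2Z$. Weil's bound and Lemma 5 give
$$\Sigma(Z)\ll Z^\varepsilon(Z^{1/2}/R+Z^{-1/6}).$$
This suffices for $Z\le R^{9/5}$. By dyadic summation, it remains to prove
$$\Sigma(Z)\ll Z^{1/2}R^{-1}(\log Z)^{-1/10}\qquad(Z\ge R^{9/5}).\tag{3.2}$$

We may assume $Z$ is large. Define $z$ by $\log z=\log Z/(60\log\log Z)$. Write $\mathfrak m=\mathfrak{rs}$, where $\mathfrak r$ collects the prime factors of norm at most $z$.

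*Case $N\mathfrak r>Z^{1/6}$.* By Rankin's trick, the sum of $\tau(\mathfrak m)$ over these $\mathfrak m$ is
$$\ll Z\log Z\sum_{\mathfrak r}\frac{\tau(\mathfrak r)}{N\mathfrak r}\Big(\frac{N\mathfrak r}{Z^{1/6}}\Big)^{1/\log z}\ll Z(\log Z)^{1+2e-10}.$$
Weil's bound and Lemma 5 show that their contribution satisfies (3.2).

*Case $N\mathfrak r\le Z^{1/6}$.* Write $\xi=\xi_1+\xi_2$. Here $\xi_1$ runs over representatives modulo $\mathfrak d^{-1}$ with denominator $\mathfrak r$, and $\xi_2$ has denominator $\mathfrak s$. Apply Weil's bound to $\xi_2$ only. Since $N\mathfrak s\ge Z^{5/6}\ge R^{3/2}$, Lemma 5 gives $\sum_{\xi_2}W_R(\xi_1+\xi_2+\eta)\ll N\mathfrak s/R$. So $\mathfrak m$ contributes
$$\ll Z^{-1/2}R^{-1}g(\mathfrak r)\tau(\mathfrak s),\qquad g(\mathfrak r)=N\mathfrak r^{-3/2}\sum_{\xi_1}|\operatorname{Kl}(\xi_1)|.$$

The function $g$ is multiplicative and $O(\tau)$. By (3.1), $g(\mathfrak p)\le0.85$ for all large primes of degree one. Hence $\sum_{\mathfrak r}g(\mathfrak r)/N\mathfrak r\ll(\log Z)^{0.85}$.

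All prime factors of $\mathfrak s$ have norm greater than $z$. For $Y=2Z/N\mathfrak r$, the standard upper bound for sums of nonnegative multiplicative functions gives
$$\sum_{N\mathfrak s\le Y}\tau(\mathfrak s)\ll\frac Y{\log Y}\prod_{z<N\mathfrak p\le Y}(1-1/p)^{-2}\ll\frac{Z(\log\log Z)^2}{N\mathfrak r\,\log Z}.$$
The total is $\ll Z^{1/2}R^{-1}(\log Z)^{-0.15}(\log\log Z)^2$, which proves (3.2). ∎

## 4. Proof of Theorem 2

Define
$$b(\xi)=\sum_\eta\hat\omega(\eta)a(\xi-\eta),\qquad c(\rho)=\frac1{\mathcal V}\sum_{\xi\in F,\ \|\xi\|=\rho}b(\xi)\hat\sigma(\xi).\tag{4.1}$$
Letting $R\to\infty$ in Lemma 6 shows that the double series converges absolutely. For the Picard group $\omega=1/\pi$ (see §6.3), which gives the formula stated in Theorem 2.

We first prove that, for $w\in C_c^\infty(0,\infty)$,
$$\sum_P\frac{\log N(P_0)}{N(P)}\,w\Big(\frac{\sqrt{N(P)}}R\Big)e\big(\rho\sqrt{N(P)}\big)=\big(C_w\,c(\rho)+o(1)\big)R^{3/2},\tag{4.2}$$
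where $C_w=e(1/8)\rho^{-1/2}\int w(u)u^{1/2}du$. By Lemma 3, the left side is
$$\sum_n\sigma(n)\omega(n)\ell(n)w(|n|/R)e(\rho|n|)+O(R^{1+\varepsilon}).$$

**Step 1: Poisson summation.** Put
$$\tilde{\mathcal U}(s)=\frac{\gamma(1+s)}{\gamma(1)}\Big(\frac1s+\frac1{s+1}\Big),\qquad \mathcal U(y)=\frac1{2\pi i}\int_{(1)}\tilde{\mathcal U}(s)y^{-s}ds.$$
The function $\tilde{\mathcal U}$ decays exponentially on vertical lines. Its only pole in $\Re s>-1$ is at $0$, with residue $1$. The functional equation (2.3) gives
$$\ell(n)=\frac1{2\pi i}\int_{(\varepsilon)}\mathcal L(1+s,n)\big(|n^2-4|\sigma(n)\big)^s\,\tilde{\mathcal U}(s)\,ds.$$
Replacing $|n^2-4|$ by $|n|^2$ changes this by $O(R^{-2+\varepsilon})$.

Expand $\mathcal L$ and $\omega$, and apply Poisson summation in $n$. Up to $O(R^{1+\varepsilon})$, the left side of (4.2) becomes
$$\frac1{\mathcal V}\sum_\eta\hat\omega(\eta)\sum_{\mathfrak q}\frac1{N\mathfrak q}\sum_{\xi\in F}a_{\mathfrak q}(\xi)\hat G_{\mathfrak q}(\xi+\eta),\tag{4.3}$$
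where
$$G_{\mathfrak q}(x)=w(|x_0|/R)\,e(\rho|x_0|)\,\sigma(x)\,\mathcal U\Big(\frac{N\mathfrak q}{|x_0|^2\sigma(x)}\Big).$$
This function is smooth and compactly supported, because $\mathcal U$ and its derivatives decay rapidly at infinity.

**Step 2: the transforms.** We claim that
$$\hat G_{\mathfrak q}(\xi)\ll R^{3/2}(1+N\mathfrak q/R^2)^{-1}W_R(\xi),\tag{4.4}$$
and that, for fixed $\mathfrak q$ and $\xi$,
$$R^{-3/2}\hat G_{\mathfrak q}(\xi)\longrightarrow C_w\,\hat\sigma(\xi)\,1_{\|\xi\|=\rho}.\tag{4.5}$$

For $y>0$ we have
$$J_0(2\pi y)=y^{-1/2}\sum_\pm e(\pm y)\mathcal J_\pm(y),\qquad y^j\mathcal J_\pm^{(j)}(y)\ll_j1,\qquad \mathcal J_\pm(\infty)=\frac{e(\mp1/8)}{2\pi}.\tag{4.6}$$
The planar Fourier transform of $w(|x_0|/R)e(\rho|x_0|)$ is
$$2\pi\int w(r/R)e(\rho r)J_0(2\pi r\|\xi\|)\,r\,dr.$$
For $\|\xi\|\ge\rho/2$, formula (4.6) and integration by parts bound this by $O(R^{3/2}(1+R|\|\xi\|-\rho|)^{-4})$. For $\|\xi\|<\rho/2$, the same bound follows by writing $J_0$ as an angular average and integrating by parts in $r$. Only finitely many derivatives of $w$ are used. When $\|\xi\|=\rho$, the transform is $(C_w+o(1))R^{3/2}$.

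For $-\frac12\le\Re s\le1$, the Fourier transform of $(4-x^2)_+^{(1+s)/2}$ at $y$ is $O((1+|s|)^2(1+|y|)^{-5/4})$. To see this, remove intervals of length $1/|y|$ at the endpoints and integrate by parts twice.

Now insert the Mellin integral for $\mathcal U$. This separates the variables, replaces $w(u)$ by $u^{2s}w(u)$, and produces the factor $(R^2/N\mathfrak q)^s$. If $N\mathfrak q\ge R^2$, integrate on $\Re s=1$. Otherwise move to $\Re s=-\frac12$ and collect the residue at $0$. This proves (4.4) and (4.5).

**Step 3: the limit.** By (4.4) and Lemmas 2, 3(b) and 6, the terms of (4.3) with $N\mathfrak m(\xi)>Z_0$ contribute
$$\ll R^{3/2}\big(Z_0^{-1/7}+(\log R)^{-1/10}\big).$$
The other $\xi$ lie in a fixed lattice. On it, $W_R(\xi+\eta)\le W_1(\xi+\eta)$, and the sum of $W_1(\xi+\eta)$ is bounded uniformly in $\eta$. So (4.5) and dominated convergence apply to these terms. Letting $R\to\infty$ and then $Z_0\to\infty$ proves (4.2).

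**Step 4: return to $E$.** Put $A(r)=r^{-5/2}w(r/R)$ and
$$G(r)=e(\rho r)\Big(\frac{A(r)}{2\pi i\rho}-\frac{A'(r)}{(2\pi i\rho)^2}\Big).$$
Then $G'(r)=A(r)e(\rho r)+O(R^{-9/2})$. We have $E(r^2)\ll r^4$, and the smooth terms $r^{2s_j}/s_j$ integrate negligibly against $G'$. Therefore
$$\int A(r)e(\rho r)E(r^2)\,dr=-\sum_P\log N(P_0)\,G\big(\sqrt{N(P)}\big)+O(R^{1/2}).$$
By (4.2), the term $A'$ contributes $O(1)$. For the term $A$, apply (4.2) to $u^{-1/2}w(u)$. The result is
$$-\frac{e(1/8)\,c(\rho)}{2\pi i\rho^{3/2}}\,R\int w+o(R).$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We must show that many coefficients $c(\rho)$ are bounded away from zero.

**Lemma 7.** *There is a nonzero $\alpha\in\mathcal O$ such that $|c(\|\alpha\varpi\|)|\gg1$, uniformly for nonzero $\varpi\in\mathcal O$ with all $|\varpi_v|\le1$.*

*Proof.* By the proof of Lemma 2, the positive integrable function
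$$\prod_{\mathfrak p\in S}(1+1/p)^{-1}\sum_j\nu_{\mathfrak p^j}(t)p^{-j}$$
on $\mathcal O_S$ has Fourier coefficients $a(\eta)$. Its integral against $\omega$ is $b(0)$, so $b(0)>0$.

At each prime, one of $\eta$ and $\xi-\eta$ has denominator at least as large as that of $\xi$. Hence Weil's bound and Lemma 3(b) give $b(\xi)\ll N\mathfrak m(\xi)^{-5/4}$.

For a small fixed $\delta_0>0$, put
$$h(\xi)=N\mathfrak m(\xi)\prod_v\max(1,|\xi_v|/\delta_0).$$
Then $b(\xi)\hat\sigma(\xi)\ll h(\xi)^{-5/4}$ for all $\xi$. If $h(\xi)=1$, then $b(\xi)\hat\sigma(\xi)\ge\frac12b(0)\hat\sigma(0)$.

Let $\mathcal T=\{u\in F:|u|=1\}$. Given $\delta>0$, it suffices to find $\alpha$ such that each $\xi=\alpha\varpi$ satisfies $h(\xi)=1$ and
$$\sum_{u\in\mathcal T,\ h(\xi u)>1}h(\xi u)^{-5/4}\le\delta\,\#\{u\in\mathcal T:h(\xi u)=1\}.\tag{5.1}$$
We take $\alpha$ divisible by a high power of every small prime, with all $|\alpha_v|$ very small. Such an $\alpha$ exists by Minkowski's theorem. If $\mathcal T=\{\pm1\}$, then (5.1) is trivial.

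Otherwise $\mathcal T$ contains a non-real $u$. Proper subfields of $F$ are totally real, so $F=\mathbb Q(u)$. Since $\bar u=u^{-1}$, the field $F$ is quadratic over $F_0=F\cap\mathbb R$, and $\mathcal T$ is the group of elements of relative norm one.

For each place $\wp$ of $F_0$ that splits in $F$, choose a place above it, and let $x_\wp(u)$ be the logarithm of the normalized absolute value of $u$ there. This maps $\mathcal T$ to $\mathcal G=\bigoplus_\wp\mathcal G_\wp$, where $\mathcal G_\wp$ is $\mathbb R$ or $\mathbb Z\log N\wp$, with Lebesgue or counting measure. By the unit theorem and the finiteness of the class number, the kernel is finite and the image $\Lambda$ is discrete and cocompact. Fix a relatively compact fundamental domain $\mathcal B$. It involves only finitely many coordinates.

From the definition of $h$,
$$h(\xi u)^{-5/4}=\Theta(x(u)),\qquad \Theta(x)=\exp\Big(-\tfrac54\sum_\wp\operatorname{dist}(x_\wp,\mathcal I_\wp)\Big),$$
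for intervals $\mathcal I_\wp\subset\mathcal G_\wp$ containing $0$. Our choice of $\alpha$ makes any prescribed finite set of these intervals as long as we wish, uniformly in $\varpi$.

Let $\mathcal P=\prod\mathcal I_\wp$. Shorten the intervals in the coordinates used by $\mathcal B$ by a fixed amount, to obtain a box $\mathcal P'$ with $\mathcal P'-\mathcal B\subset\mathcal P$. Since $\Theta$ varies by a bounded factor on translates of $\mathcal B$, tiling gives
$$\#(\Lambda\cap\mathcal P)\gg\operatorname{vol}\mathcal P',\qquad\sum_{x\in\Lambda\setminus\mathcal P}\Theta(x)\ll\int_{\mathcal G}\Theta-\operatorname{vol}\mathcal P'.$$
Finally, $\int\Theta=\prod_\wp(\operatorname{vol}\mathcal I_\wp+\epsilon_\wp)$. Here $\epsilon_\wp=8/5$ at real places and $\epsilon_\wp=2/(N\wp^{5/4}-1)$ at finite places. As $\sum\epsilon_\wp<\infty$, we can make $\int\Theta/\operatorname{vol}\mathcal P'$ arbitrarily close to $1$. This proves (5.1). ∎

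Theorem 2, applied with one $\rho$ for which $c(\rho)\ne0$ and with $w$ supported in $(1,\sqrt2)$, now gives the first assertion of Theorem 1.

For the second assertion we use linear independence of square roots, an idea of Ingham from the circle problem. A positive proportion of rational primes $p$ split completely in the normal closure of the Hilbert class field of $F$. For each, choose a principal prime $(\varpi_p)$ of $F$ above $p$. After multiplying by a unit, we may assume that $\varpi_p$ has modulus at most $1$ at all real places and that $|\varpi_p|\ll\sqrt p$. Put $\rho_p=\|\alpha\varpi_p\|$. By Lemma 7,
$$\sum_p|c(\rho_p)|\rho_p^{-3/2}\gg\sum_pp^{-3/4}=\infty.\tag{5.2}$$

Let $\tilde F\subset\mathbb C$ be the normal closure of $F$. It contains $\|\xi\|^2$ for every $\xi\in F$. Since $p$ splits completely, $\varpi_p$ and $\overline{\varpi_p}$ generate coprime squarefree ideals of $\tilde F$. So the $\rho_p^2$ lie in distinct square classes of $\tilde F$.

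Square roots from distinct square classes are linearly independent over $\tilde F$. Hence a signed sum of two or more distinct $\rho_p$ is nonzero and is not of the form $\pm\|\xi\|$. In particular $c$ vanishes at its absolute value.

Let $f(r)=r^{-5/2}E(r^2)$ and $w(u)=u^{3/2}\phi(\log u)$. Write $\langle\cdot\rangle_R$ for the normalized average with weight $w(r/R)$. By Lemma 4,
$$\langle f\rangle_R\ll R^{-5/2}|E_1(R^2)|\to0.$$
For a finite set of our primes, form the nonnegative Riesz product
$$\Pi_\pm(r)=\prod_p\big(1\pm\Re(z_pe(\rho_pr))\big),$$
where $|z_p|=1$ and $z_pe(3/8)c(\rho_p)>0$. Expanding the product and applying Theorem 2 gives
$$\langle\Pi_\pm\rangle_R\to1,\qquad\langle\pm f\,\Pi_\pm\rangle_R\to\frac1{2\pi}\sum_p|c(\rho_p)|\rho_p^{-3/2}.$$
By (5.2), the last sum can be made arbitrarily large. With $R^2=\sqrt2\,V$, these averages involve only $r^2\in[V,2V]$. This proves Theorem 1. ∎

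## 6. Proof of Theorem 3

Now $F=\mathbb Q(i)$ and $\Gamma$ is the Picard group. Put $V=R^2$. We write $\|\cdot\|_\infty$ and $\|\cdot\|_2$ for the supremum and the root mean square over a range $X=r^2\asymp V$.

### 6.1. The smoothed remainder

**Lemma 8.** *For $1\le T\le R^{99/100}$,*
$$\|E_T\|_\infty\ll R^{5/2+\varepsilon}T^{3/4},\qquad\|E_T\|_2\ll R^{5/2+\varepsilon}T^{1/4}.$$

*Proof.* Let $\mathcal S(U,X)=\sum_{t_j>0}X^{it_j}e^{-t_j/U}$. For $1\le U\le V^{0.499}$ we claim that
$$\|\mathcal S\|_\infty\ll V^{1/4+\varepsilon}U^{7/4},\qquad\|\mathcal S\|_2\ll V^{1/4+\varepsilon}U^{5/4}.\tag{6.1}$$
There are $O(t^2)$ spectral parameters in $[t,t+1]$ for $t\ge1$ [BCCFL, (2.1)]. Inserting a smooth majorant and expanding the square therefore gives
$$\Big\|\sum_jc_jX^{it_j}\Big\|_2^2\ll\sum_j(1+t_j)^2|c_j|^2.\tag{6.2}$$
Together with the trivial bound $\mathcal S\ll U^3$, this proves (6.1) for $U\le V^{1/5}$.

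For larger $U$, put $Y=U^{5/2}V^{-1/2}$. We use the Kuznetsov formula as in [CCL, §3], with
$$h(t)=\frac{\sinh((\pi+i\log X-1/U)t)}{\sinh\pi t}=X^{it}e^{-t/U}+O(e^{-\pi t}\log X)\qquad(t>0).$$
For a bounded smooth weight $f$ supported on $[\sqrt Y,\sqrt{2Y}]$, it gives
$$\sum_jh(t_j)=\frac{c_1}Y\sum_{n\in\mathbb Z[i]}f(|n|)(\mathcal K_n+\mathcal C_n)+\frac{c_2}Y\int_{(1/2)}\tilde f(2s)\sum_jh(t_j)L(s,u_j\otimes u_j)\,ds.$$
Here $u_j$ runs over the Hecke–Maass cusp forms, and $\tilde f(2s)\ll Y^{1/2}|s|^{-A}$. The Kloosterman term is $\mathcal K_n$, and $\mathcal C_n$ consists of the diagonal and Eisenstein terms.

We need a sharper bound for $\mathcal C_n$ than the one used in [CCL]. The diagonal term is a multiple of $\int t^2h(t)\,dt$. This is $O(\log X)$, because $\int_0^\infty t^2X^{it}e^{-t/U}dt=2(1/U-i\log X)^{-3}$. The Eisenstein term is $\ll\tau(n)^2\int|h(t)||\zeta_F(1+it)|^{-2}dt$. Thus $\mathcal C_n\ll V^\varepsilon U$.

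In the present range, [CCL, Remark 4.4 and Proposition 3.1] state that
$$\|\mathcal K_n\|_\infty\ll V^\varepsilon(YUV)^{1/2},\qquad\|\mathcal K_n\|_2^2\ll V^\varepsilon(YV+U^3).$$
The first of these bounds is originally due to Koyama.

By [LQ, Theorem 1], for $\Re s=\frac12$ and $H\ge1$,
$$\sum_{t_j\le H}|L(s,\operatorname{sym}^2u_j)|^2\ll|s|^{12}H^{3+\varepsilon}.$$
The function $L(s,u_j\otimes u_j)$ equals $\zeta_F(s)\zeta_F(2s)^{-1}L(s,\operatorname{sym}^2u_j)$ times a constant of size $O(t_j^\varepsilon)$; see [CCL, §5]. By Cauchy–Schwarz and (6.2), the Rankin–Selberg term is therefore $O(Y^{-1/2}U^{3+\varepsilon})$ pointwise, and $O(Y^{-1/2}U^{5/2+\varepsilon})$ in root mean square. Our choice of $Y$ now gives (6.1).

Finally, split the sum in Lemma 4 smoothly into dyadic ranges $t_j\asymp U$. Those with $U>TV^\varepsilon$ are negligible. Each other piece is $XU^{-1}\sum X^{it_j}w(t_j/U)$, with $w$ in a bounded subset of $C_c^\infty(0,\infty)$. Writing $w(y)e^y=\int\check w(u)e^{iuy}du$, we have
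$$\sum_jX^{it_j}w(t_j/U)=\int_{|u|\le U}\check w(u)\,\mathcal S(U,Xe^{u/U})\,du+O(1).$$
The lemma follows from (6.1). ∎

### 6.2. A sixth moment

Put $\ell_Z(n)=\sum_{\mathfrak q}\lambda_{\mathfrak q}(n)N\mathfrak q^{-1}e^{-N\mathfrak q/Z}$.

**Lemma 9.** *For $1\le Z\le R^3$,*
$$\sum_{|n|\asymp R}|\ell(n)-\ell_Z(n)|^6\ll R^\varepsilon(1+R^4/Z^3).$$

*Proof.* Heath-Brown's quadratic large sieve holds over $\mathbb Q(i)$ [On, GL]. It states that
$$\sum_{N(d)\le D}\Big|\sum_{N(q)\le M}c_q\Big(\frac dq\Big)\Big|^2\ll(DM)^\varepsilon(D+M)\sum|c_q|^2,$$
where $d$ and $q$ are odd and squarefree. Separating square factors and powers of $1+i$, and using Minkowski's inequality, we deduce
$$\sum_\chi\Big|\sum_{N\mathfrak q\le M}c_{\mathfrak q}\chi(\mathfrak q)\Big|^2\ll(DM)^\varepsilon(D+M)M\max|c_{\mathfrak q}|^2.\tag{6.3}$$
Here $\chi$ runs over the primitive quadratic Hecke characters whose conductor has norm at most $D$. We take $D\asymp R^4$.

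For dyadic $M\le R^5$, put
$$A_M(\chi)=\frac1M\int_{\mathbb R}\Big|\sum_{M/2\le N\mathfrak q\le2M}\chi(\mathfrak q)N\mathfrak q^{it}\Big|\frac{dt}{1+t^2}.$$
Applying (6.3) to the cube of the inner sum gives
$$\sum_\chi A_M(\chi)^6\ll R^\varepsilon(1+R^4/M^3).\tag{6.4}$$

For $Y>0$, let $\mathcal E(Y,\chi)=L(1,\chi)-\sum\chi(\mathfrak q)N\mathfrak q^{-1}e^{-N\mathfrak q/Y}$. A smooth dyadic partition writes this as a sum of pieces
$$\min(1,M/Y)\,M^{-1}\sum_{\mathfrak q}\chi(\mathfrak q)w(N\mathfrak q/M).$$
The weights $w$ are supported in $[\frac12,2]$, with derivatives bounded uniformly in $M$ and $Y$. By the convexity bound each piece is $O(R^{1+\varepsilon}M^{-1/2})$, which handles $M>R^5$. Mellin inversion for the other pieces gives
$$\mathcal E(Y,\chi)\ll R^{-1}+\sum_{M\le R^5}\min(1,M/Y)A_M(\chi).$$

By Lemma 1,
$$\ell(n)-\ell_Z(n)=\sum_{\mathfrak a}\frac{\beta_n(\mathfrak a)}{N\mathfrak a}\,\mathcal E(Z/N\mathfrak a,\chi_n).$$
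We have $N\mathfrak a^{-1/2}\min(1,MN\mathfrak a/Z)\le\min(1,M/Z)^{1/2}$. So (2.2) gives
$$\ell(n)-\ell_Z(n)\ll R^\varepsilon\Big(R^{-1}+\sum_{M\le R^5}\min(1,M/Z)^{1/2}A_M(\chi_n)\Big).$$
Now take sixth powers, and use (2.1) and (6.4). ∎

### 6.3. Thin annuli

Fix $\varphi\in C_c^\infty(-1,1)$, and put
$$G(z)=|z|^2\varphi\big(T\log(|z|/r)\big),\qquad\Delta_T(r)=R^{-2}\Big(\sum_n\ell(n)G(n)-\int_{\mathbb C}G\Big).$$

**Lemma 10.** *We have*
$$\|\Delta_T\|_\infty\ll R^\varepsilon(R^{5/3}T^{-5/6}+R^{7/6}T^{-1/6})\qquad(1\le T\le R),$$
$$\|\Delta_T\|_2\ll R^\varepsilon(R^{5/3}T^{-1}+R^{2/3})\qquad(1\le T\le R^2).$$

*Proof.* We omit factors $R^\varepsilon$. Put $a_Z(\xi)=\sum a_{\mathfrak q}(\xi)N\mathfrak q^{-1}e^{-N\mathfrak q/Z}$. Lemma 2 gives
$$a_Z(\xi)\ll N\mathfrak m^{-3/2+\varepsilon}e^{-N\mathfrak m/Z},\qquad a_Z(0)=1+O(Z^{-1/2+\varepsilon}).$$
By Poisson summation,
$$\Delta_T=\Delta'+\Delta''+O(R^2T^{-1}Z^{-1/2}),\tag{6.5}$$
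where
$$\Delta'=R^{-2}\sum_n(\ell(n)-\ell_Z(n))G(n),\qquad\Delta''=R^{-2}\sum_{\xi\ne0}a_Z(\xi)\hat G(\xi).$$

*The term $\Delta'$.* By the divisor bound, the support of $G$ contains $O(R^2/T)$ Gaussian integers. Each $n$ lies in it for a proportion $O(1/T)$ of the radii $r\asymp R$. Hölder's inequality and Lemma 9 give
$$\|\Delta'\|_\infty\ll(R^2/T)^{5/6}(1+R^{2/3}Z^{-1/2}),\tag{6.6}$$
$$\|\Delta'\|_2^2\ll\frac{R^2}{T^2}\sum_{|n|\asymp R}|\ell(n)-\ell_Z(n)|^2\ll\frac{R^{10/3}}{T^2}(1+R^{4/3}/Z).\tag{6.7}$$

*The term $\Delta''$.* By (4.6) and integration by parts, with $y=r\|\xi\|$,
$$\hat G(\xi)=\frac{r^4}{T\sqrt y}\sum_\pm e(\pm y)\Psi_\pm(y),\qquad y^j\Psi_\pm^{(j)}(y)\ll(1+y/T)^{-A}.$$
Write $2\xi=k/m$ in lowest terms. Split into dyadic blocks $|k|^2\asymp H$, $|m|^2\asymp M$, and put $y_0=R(H/M)^{1/2}$. Blocks with $M>ZR^\varepsilon$ or $y_0>TR^\varepsilon$ are negligible.

A block has $O(HM)$ terms, where $HM=(My_0/R)^2$. Each term is $O(\mathcal A)$, where $\mathcal A=R^2T^{-1}y_0^{-1/2}M^{-3/2}$. Since $\mathcal AHM=T^{-1}y_0^{3/2}M^{1/2}$, we obtain
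$$\|\Delta''\|_\infty\ll(TZ)^{1/2}.\tag{6.8}$$

For the mean square, treat each sign separately, insert a smooth majorant in $r$, and integrate by parts twice. The mean square of a block is
$$\ll\mathcal A^2\sum_{\xi,\xi'}\big(1+R\,\big|\|\xi\|-\|\xi'\|\big|\big)^{-2}.$$
The integers $j=|km'|^2$ and $j'=|k'm|^2$ are of size $HM$, and determine $(\xi,\xi')$ up to $O(R^\varepsilon)$ choices. Also $R|\|\xi\|-\|\xi'\||\asymp y_0|j-j'|/(HM)$. So the last display is
$$\ll\mathcal A^2HM\Big(1+\frac{HM}{y_0}\Big)=\frac{y_0^2}{T^2}\Big(\frac{R^2}{My_0}+M\Big).$$
Since $My_0\ge R$, this gives
$$\|\Delta''\|_2^2\ll R+Z.\tag{6.9}$$

For the first assertion, take $Z=R^{7/3}T^{-4/3}$ in (6.5), (6.6) and (6.8). For the second, take $Z=R^{4/3}$ in (6.5), (6.7) and (6.9). ∎

With $T=1$ and a nonzero $\varphi\ge0$, Lemma 10 gives $\sum\ell(n)G(n)\sim\int G$. Comparing with $\psi(X)\sim X^2/2$ shows that the constant in Lemma 3(c) is $\omega=1/\pi$.

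### 6.4. Conclusion

Put
$$D(r)=\sum_{2<|n|\le r}|n|^2\ell(n)-\int_{|z|\le r}|z|^2dz,\qquad D_T(r)=\int\phi(t)D(re^{t/T})\,dt.$$
Both $N(P)$ and $|n^2-4|$ equal $|n|^2+O(1)$. So Lemma 3 and the divisor bound give $\pi E(r^2)=D(r)+O(r^{2+\varepsilon})$.

We have $D_{2T}-D_T=R^2\Delta_T$, with $\varphi(u)=\int_{2u}^u\phi$. We also have the trivial bound $D-D_T\ll R^{4+\varepsilon}/T$ for $T\le R^2$.

Telescope over $T,2T,4T,\dots$, stopping at size $R$ for the pointwise bound and at size $R^2$ for the mean square. For $1\le T\le R^{99/100}$, Lemmas 8 and 10 give
$$\|E\|_\infty\ll R^{2+\varepsilon}\big(R^{1/2}T^{3/4}+R^{5/3}T^{-5/6}+R^{7/6}T^{-1/6}+R\big),$$
$$\|E\|_2\ll R^{2+\varepsilon}\big(R^{1/2}T^{1/4}+R^{5/3}T^{-1}+R^{2/3}\big).$$
Taking $T=R^{14/19}$ in the first bound gives $R^{58/19+\varepsilon}$. Taking $T=R^{14/15}$ in the second gives $R^{41/15+\varepsilon}$. Since $V=R^2$, these are (1.2) and (1.1). ∎
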